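\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{float}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{maintheorem*}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cX}{\mathcal{X}_g}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\Mg}{\overline{M}_g}
\newcommand{\cMg}{\overline{\mathcal{M}}_g}
\newcommand{\Bs}{\mathbf{B}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\Res}{\operatorname{Res}}
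\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\codim}{\operatorname{codim}}

\begin{document}

\title[$A$ and $D$ singularities in the Hassett--Keel program]{Irreducible curves with $A$ and $D$ singularities in the log canonical models of $\Mg$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Alper, Fedorchuk and Smyth predicted the value of $\alpha$ at which each simple curve singularity enters the log canonical models $\Mg(\alpha)$. We prove their prediction for every singularity of type $A$ or $D$ in large genus. For each $\alpha>3/8$ and all large $g$, we determine which irreducible curves with these singularities belong to $\Mg(\alpha)$. Away from the critical values, their moduli space is an open subset of $\Mg(\alpha)$. We also show that the Hassett--Keel program in genus $g\geq 6$ has at least $g-2$ critical values. The proof builds sections from Wronskians and resultants, and reduces their nonvanishing to an inequality for the areas of convex regions.
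\end{abstract}

\maketitle

\section{Introduction}

In the classical GIT construction of $\Mg$, every curve with a singularity worse than a node is unstable \cite{Mumford}. Jackson and Swinarski \cite{JS} computed the worst one-parameter subgroup for toric rational curves with one unibranch singularity. They read the Hilbert--Mumford function as the area under a convex graph, and compared this area with the semigroup of the singularity. Their principal motivation was to build moduli spaces for the singular curves that the classical construction discards.

The Hassett--Keel program proposes a natural place to find such moduli spaces, namely the log canonical models
\[
\Mg(\alpha)=\Proj\bigoplus_{n\geq0}H^0\bigl(\cMg,\lfloor n(K+\alpha\delta)\rfloor\bigr).
\]
For $9/11<\alpha\leq1$ this is $\Mg$ \cite{CH}. Cusps appear at $\alpha=9/11$ \cite{HH1}, tacnodes at $7/10$ \cite{HH2}, and ramphoid cusps at $2/3$ \cite{AFSW}. To our knowledge, these are the only steps in the literature for general $g$.

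Alper, Fedorchuk and Smyth \cite{AFS} attached a number $\alpha(p)$ to each Gorenstein singularity $p$ with $\Gm$-action, and predicted that $p$ enters the program at $\alpha=\alpha(p)$. In types $A$ and $D$ their values are
\begin{gather*}
\alpha(A_{2j-1})=\frac{3j+8}{8j+4},\qquad
\alpha(A_{2j})=\frac{3j^2+8j-2}{8j^2+4j-1},\\
\alpha(D_{2j})=\alpha(D_{2j+1})=\frac{3j+4}{8j+2}.
\end{gather*}
These decrease to $3/8$. Their character computation shows that a singularity cannot appear too early; Chen--Yu \cite{CY} and Tasin--Viviani \cite{TV} have developed this side of the problem further. To show that a singularity does appear, one needs sections of multiples of $K+\alpha\delta$ that do not vanish at the singular curve. We construct such sections.

We work over $\CC$. Let $\cX$ be the stack of connected reduced projective curves of arithmetic genus $g$ with planar singularities and ample dualizing sheaf. It contains $\cMg$ as a dense open substack, so there is a rational map $\varphi_\alpha\colon\cX\dashrightarrow\Mg(\alpha)$.

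\begin{maintheorem*}
Let $\alpha\in(3/8,9/11]$ be rational, and let $g\geq 64(2-\alpha)^2/(8\alpha-3)^2$. Consider the irreducible curves $C$ in $\cX$ whose singularities are all of type $A$ or $D$.
\begin{enumerate}
\item The map $\varphi_\alpha$ is defined at $C$ if and only if $\alpha\leq\alpha(p)$ for every singular point $p$ of $C$.
\item The curves with $\alpha<\alpha(p)$ for every $p$ form a smooth separated Deligne--Mumford stack. The map $\varphi_\alpha$ identifies its coarse moduli space with an open subset of $\Mg(\alpha)$.
\end{enumerate}
\end{maintheorem*}

For a curve with one singular point the bound on $g$ is linear. In every genus $g\geq6$, the singularity $A_k$ enters at the predicted value for $2\leq k<g$, and so does $D_k$ for $5k\leq2g+2$. The corresponding hyperelliptic tails and bridges enter the stable base locus of $K+\alpha\delta$ at exactly these values (Corollary \ref{cor:walls}). For smooth curves our argument recovers the sharp bound $\alpha>(3g+8)/(8g+4)$ of Cornalba--Harris \cite{CH} and Cacciola--Lopez--Viviani \cite{CLV}.

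The results have two limits. We show that $E_6$, $E_7$ and $E_8$ also appear, but we locate their entry values only within short intervals (Theorem \ref{thm:large}). We also do not describe all the reducible curves in $\Mg(\alpha)$, so this is not a modular interpretation of the whole space. Other moduli spaces of curves with $A$ and $D$ singularities are studied in \cite{Fedorchuk,GMP,Adm}.

To prove the theorem, we set up a GIT problem for curves with a basis of $H^0(\omega)$. As in \cite{Mumford,JS}, a one-parameter subgroup gives a convex region at each point of the normalization, and areas bound its weight. The new step is to include all iterated Wronskians of the basis. This forces the region at each singular branch to contain a specific point just before the conductor. Above that point, the value semigroups of the branches give exactly the predicted constants. Below it we use Clifford's theorem, in the manner of Xiao's proof of the slope inequality \cite{Xiao}.

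\subsection{Outline of the paper}
Section \ref{sec:convex} reduces the construction of sections to convex geometry. Section \ref{sec:wronskian} derives the constraint imposed by Wronskians. Sections \ref{sec:below} and \ref{sec:above} give the estimates on the two sides of the conductor. We combine them in Section \ref{sec:main} to prove the Main Theorem, and Section \ref{sec:examples} treats examples. One case-by-case verification is postponed to Appendix \ref{app}.

\section{Stability of framed curves as a problem in convex geometry}\label{sec:convex}

Throughout, $g\geq6$ and $d=2g-2$.

\subsection{The divisors $\kappa-\sigma\lambda$}
The stack $\cX$ is smooth, irreducible and of finite type. The complement of $\cMg$ has codimension at least two, so sections of line bundles extend from $\cMg$ to $\cX$. Let $\lambda$ be the Hodge line bundle and let $\kappa=\langle\omega,\omega\rangle$ be the Deligne pairing \cite{Deligne}. Since $K=13\lambda-2\delta$ and $\kappa=12\lambda-\delta$, we have
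\[
K+\alpha\delta=(2-\alpha)(\kappa-\sigma\lambda),\qquad
\sigma=\frac{11-12\alpha}{2-\alpha},\qquad \alpha=\frac{11-2\sigma}{12-\sigma}.
\]
We always relate the rational numbers $\alpha$ and $\sigma$ in this way. The range $3/8<\alpha\leq9/11$ becomes $1\leq\sigma<4$. Write $\Bs(\sigma)\subset\cX$ for the common zero locus of all sections of positive multiples of $\kappa-\sigma\lambda$.

For $0\leq\alpha<1$, the class $K+\alpha\delta$ is the pullback of the log canonical class of a klt pair on $\Mg$ \cite{HH1}. We use two consequences of \cite{BCHM}. First, its section ring is finitely generated, so $\Mg(\alpha)$ is a normal projective variety when nonempty. Second, if two such classes are big, then their bigraded section ring is finitely generated. The latter follows from \cite[Cor.~1.1.9]{BCHM} by adding to each boundary a small multiple of the class, written as ample plus effective.

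\subsection{Wronskians and resultants}
A \emph{frame} on a curve $C$ in $\cX$ is a basis $\eta_1,\ldots,\eta_g$ of $H^0(C,\omega)$ together with a generator $\xi$ of the fibre of $\kappa$. Framed curves form a torsor $P\to\cX$ under $G=\mathrm{GL}_g\times\Gm$.

In a family of planar curves, a local generator $\omega_0$ of $\omega$ defines a derivation $\partial$ by $df=\partial(f)\,\omega_0$. For a local equation $F(x,y)=0$ and $\omega_0=dx/F_y$, it is $F_y\partial_x-F_x\partial_y$. The \emph{Wronskian} of $r$ sections $a_j=f_j\omega_0^m$ of $\omega^m$ is
\[
\Wr(a_1,\ldots,a_r)=\det\bigl(\partial^{i-1}f_j\bigr)_{1\leq i,j\leq r}\;\omega_0^{\,rm+\binom r2}.
\]
It does not depend on $\omega_0$.

\begin{definition}
A \emph{differential monomial} is a formal expression built from $\eta_1,\ldots,\eta_g$ by repeatedly taking products, and Wronskians of $r\geq2$ expressions of equal degree. Its \emph{degree} is the power of $\omega$ in which it takes values.
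\end{definition}

There are finitely many differential monomials $a_I$ of a given degree $m$, and each involves at most $m$ letters. Each is a section of $\omega^m$ on the universal curve over $P$.

\begin{lemma}\label{lem:embed}
If $C$ is irreducible, then $\omega$ is globally generated, and the differential monomials of degree $3$ embed $C$.
\end{lemma}
\begin{proof}
By \cite[Thm.~1.6]{Hartshorne}, $\omega$ is globally generated, and it is very ample unless $C$ is a double cover of $\mathbb P^1$. In that case any subscheme of length two lies in a chart $y^2=F(x)$. With $\eta=dx/y$, the sections $\eta^3$, $x\eta^3$ and $\Wr(\eta,x\eta)=y\eta^3$ embed this chart.
\end{proof}

Let $\cA=H^0(P,\cO)$. Summing over the differential monomials of degree $m$, define the \emph{resultant}
\[
\Res_m(X,Y)=\Bigl\langle\sum X_Ia_I,\ \sum Y_Ia_I\Bigr\rangle\Big/\xi^{m^2}.
\]
This is a polynomial in $X,Y$ with coefficients in $\cA$. Indeed, its order along a prime divisor of the smooth parameter stack is the local intersection number of two effective divisors in $|\omega^m|$ with no common horizontal component. That number is nonnegative because $\omega$ is relatively ample. On an irreducible curve, $\Res_m$ has bidegree $(md,md)$, and it vanishes exactly when the two sections have a common zero.

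\subsection{The numerical criterion}
A \emph{weight vector} is an element $w=(\rho_1,\ldots,\rho_g;e)\in\RR^{g+1}$. We write $|\rho|=\sum\rho_i$, which may be negative. An integral $w$ gives the one-parameter subgroup $z^w\cdot(\eta_i;\xi)=(z^{\rho_i}\eta_i;z^e\xi)$. An eigenfunction $f\in\cA$ for the diagonal torus satisfies $f(z^w\cdot v)=z^{\langle f,w\rangle}f(v)$, and we extend this pairing linearly to real $w$. Sections $s$ of $n(\kappa-\sigma\lambda)$ are the same as semi-invariants in $\cA$ with
\[
\langle s,w\rangle=n(\sigma|\rho|-e).
\]

\begin{definition}
A weight vector $w$ is \emph{admissible} at $v\in P(\CC)$ if $\langle f,w\rangle\geq0$ for every eigenfunction $f\in\cA$ with $f(v)\neq0$.
\end{definition}

\begin{proposition}\label{prop:criterion}
Let $1\leq\sigma<4$, and let $\cU\subset\cX$ be a nonempty open substack of irreducible curves. Suppose that at every framed curve over $\cU$, every nonzero admissible weight vector satisfies $e<\sigma|\rho|$. Then $\cU$ is disjoint from $\Bs(\sigma)$, it is a separated Deligne--Mumford stack, and $\varphi_\alpha$ induces an open immersion of its coarse space into $\Mg(\alpha)$.
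\end{proposition}
\begin{proof}
Let $P_\cU$ be the preimage of $\cU$. Let $Z$ be the compact set of unit weight vectors with $e\geq\sigma|\rho|$. For $w\in Z$, the eigenfunctions with $\langle f,w\rangle<0$ have no common zero on $P_\cU$. Finitely many of them already have no common zero, and these remain negative on a neighbourhood of $w$. So one finite set of eigenfunctions serves for all of $Z$. Choose a finitely generated $G$-stable subalgebra $\cA'\subset\cA$ containing this set and the coefficients of $\Res_3$.

Every one-parameter subgroup of $G$ is conjugate to a diagonal one. Thus, at a point of the image of $P_\cU$ in $\Spec\cA'$, every nontrivial one-parameter subgroup having a limit pairs positively with the character $\sigma|\rho|-e$. By the affine Hilbert--Mumford criterion \cite[Prop.~2.5]{King}, the point is stable for this character. In particular $\cU\cap\Bs(\sigma)=\emptyset$.

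Recall that $G$ acts properly on the stable locus, and that semi-invariants separate stable orbits \cite{MFK}. By Lemma \ref{lem:embed}, $\Res_3$ is the Chow form of an embedding of the curve, so it determines the curve. Hence $\varphi_\alpha$ is injective on isomorphism classes in $\cU$.

The same embedding exhibits $P_\cU$ as a retract of the bundle of frames over an open subscheme of a Hilbert scheme. So $P_\cU$ is a separated scheme. It maps equivariantly to a scheme with proper $G$-action, so $G$ acts properly on it. Therefore $\cU=[P_\cU/G]$ is a separated Deligne--Mumford stack, and it has a coarse space $U$ \cite{KM}. The map $U\to\Mg(\alpha)$ is dominant and injective, hence birational. It is an open immersion by Zariski's main theorem.
\end{proof}

\subsection{The convex regions}\label{subsec:regions}
Fix an irreducible framed curve $C$ with normalization $\widetilde C$, and an admissible weight vector $w$. The \emph{weight} of a differential monomial is the sum of the $\rho_i$ over its letters. Let $F^m_t\subset H^0(C,\omega^m)$ be the span of the differential monomials of degree $m$ and weight at most $t$. For $x\in\widetilde C$, let $\ord_x a$ be the order of vanishing of $a$ as a section of the pullback of $\omega^m$.

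\begin{definition}
The \emph{point} of a nonzero $a\in F^m_t$ is $(\ord_x a,\,t)/m\in\RR^2$. Let $\Delta_x$ be the closure of the set of all these points, as $m$, $t$ and $a$ vary.
\end{definition}

This is a filtered Okounkov body in the sense of \cite{BC}. We use coordinates $(u,t)$. The region $\Delta_x$ is convex, because we can multiply sections, and it is preserved by upward translation. Its lowest height $t_*$ is finite and independent of $x$.

By Lemma \ref{lem:embed}, differential monomials span $H^0(\omega^m)$ for large $m$ divisible by $3$. That space has sections of order $0$ and of order at least $md-g$ at $x$, and all weights are at most $m\max|\rho_i|$. So $\Delta_x$ is the region above the graph of a continuous convex function $f_x\colon[0,d]\to\RR$ with minimum $t_*$.

For $t>t_*$ put
\[
b_x(t)=\min\{u:(u,t)\in\Delta_x\},\qquad b(t)=\sum_{x\in\widetilde C}b_x(t).
\]
Each $b_x$ is convex and nonincreasing, and vanishes for $t>\max\rho_i$. Some nonzero section has its points at height $t$, so the sum is finite and $b(t)\leq d$.

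The next bound comes from Mumford's formula for the Chow weight \cite[Thm.~2.9]{Mumford}; compare the toric formula in \cite{JS}.

\begin{proposition}\label{prop:area}
We have $e\leq 2dt_*+2\int_{t_*}^\infty b(t)\,dt$.
\end{proposition}
\begin{proof}
Define $t_m$ and $b^{(m)}$ like $t_*$ and $b$, using the convex hulls of the points of degree $m$ only. Give $X_I$ and $Y_I$ the weight $w_I$ of $a_I$. Let $\nu_m$ be the least weight of a monomial occurring in $\Res_m$ at $C$. Its coefficient is an eigenfunction whose pairing with $w$ is $\nu_m-m^2e$. Admissibility gives $e\leq\nu_m/m^2$. We claim that
\begin{equation}\label{eq:mumford}
\nu_m/m^2=2dt_m+2\int_{t_m}^\infty b^{(m)}(t)\,dt .
\end{equation}

Discard the $a_I$ that vanish on $C$, and regard the other $w_I$ as independent variables. Both sides are continuous and positively homogeneous, and they change equally when a constant is added to all $w_I$. So we may assume that the $w_I$ are integers with minimum $0$. For general $X,Y$, the number $\nu_m$ is then the intersection number of the curves
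\[
\sum X_Iz^{w_I}a_I=0\qquad\text{and}\qquad\sum Y_Iz^{w_I}a_I=0
\]
on $\widetilde C\times\Spec\CC[[z]]$. They meet only at the common zeros of the $z^{w_I}a_I$. At such a point, with local parameter $\zeta$ at $x$, they are two general members of the monomial ideal $(\zeta^{\ord_xa_I}z^{w_I})$. Their local intersection number is twice the area under its Newton polygon. This proves \eqref{eq:mumford}.

As $m$ runs through the factorials, $t_m$ decreases to $t_*$, and $b^{(m)}(t)$ decreases to $b(t)$ for $t>t_*$. The proposition follows by dominated convergence.
\end{proof}

\section{The constraint imposed by Wronskians}\label{sec:wronskian}

We keep the notation of Section \ref{subsec:regions}. Let $\fc$ be the conductor of $C$, let $c_x$ be its order at $x\in\widetilde C$, and put $k_x=c_x-1$. Thus $k_x=-1$ over a smooth point. Over a singular point $p$ we have $k_x\geq0$ and $\sum_{x\mapsto p}k_x=\mu_p-1$, where $\mu_p$ is the Milnor number. Put
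\[
\chi=\chi(C)=d-\sum_{p\text{ singular}}(\mu_p-1).
\]
This is minus the Euler characteristic of the smooth locus of $C$.

A generator of $\omega$ has a pole of order $c_x$ at $x$. So $\partial$ is a unit times $\zeta^{c_x}\,d/d\zeta$. If $a_1,\ldots,a_r$ have distinct orders at $x$, it follows that
\begin{equation}\label{eq:order}
\ord_x\Wr(a_1,\ldots,a_r)=\sum_j\ord_xa_j+k_x\binom r2 .
\end{equation}

\begin{lemma}\label{lem:tangent}
If $f_x$ is differentiable at $u_0\in(0,d)$, then $f_x(u_0)\leq f_x'(u_0)(u_0-k_x)$.
\end{lemma}
\begin{proof}
The affine function $\Lambda(u,t)=t-f_x(u_0)-f'_x(u_0)(u-u_0)$ is nonnegative on $\Delta_x$. We must show that $\Lambda(k_x,0)\geq0$. Suppose instead that $\Lambda(k_x,0)<0$.

Fix $\eta,\eta'\in H^0(\omega)=F^1_{\max\rho_i}$ with $\ord_x\eta=0$ and $\ord_x\eta'=h>0$. Let $\varepsilon>0$ be small. Approximate the points of the graph over $u_0$ and $u_0+2\varepsilon$ by the points of sections $a$ and $a'$. After taking powers, these have a common degree $m_0$. By differentiability, we can arrange that $\Lambda$ is $o(\varepsilon)$ at both points, and that
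\[
D:=\ord_xa'-\ord_xa\geq\varepsilon m_0 .
\]
Put $q=\lceil D/h\rceil-1$, and consider the sections
\[
a^{n-i}(a')^i\,\eta^{q-l}(\eta')^l,\qquad 0\leq i\leq n,\quad 0\leq l\leq q .
\]
There are $r=(n+1)(q+1)$ of them, all of degree $m=nm_0+q$. Their orders at $x$ are distinct, because $qh<D$. Let $\Lambda_n$ be the average of $\Lambda$ over their points.

By \eqref{eq:order}, the point of their Wronskian is a weighted average. Each of the $r$ points has mass $m$, and $(k_x,0)$ has mass $\binom r2$. This average lies in $\Delta_x$, so
\[
0\leq\Lambda_n+\frac{r-1}{2m}\,\Lambda(k_x,0).
\]
As $n\to\infty$, the number $\Lambda_n$ tends to the average of $\Lambda$ at the points of $a$ and $a'$. The factor $(r-1)/(2m)$ tends to $(q+1)/(2m_0)\geq\varepsilon/(2h)$. Hence $0\leq o(\varepsilon)+\varepsilon\Lambda(k_x,0)/(2h)$, which is false for small $\varepsilon$.
\end{proof}

\begin{corollary}\label{cor:constraint}
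Suppose that $\chi>0$.
\begin{enumerate}
\item If $x$ lies over a singular point, then $f_x(k_x)\leq0$.
\item If $x$ lies over a smooth point, then $f_x(0)\leq\max\{t_*,0\}$.
\end{enumerate}
\end{corollary}
\begin{proof}
In the first case $0\leq k_x<d$, so $f_x'$ is bounded above near $k_x$. Let $u_0$ decrease to $k_x$ in Lemma \ref{lem:tangent}.

In the second case, if $f_x$ is nondecreasing, then $f_x(0)=t_*$. Otherwise $f'_x(u_0)<0$ for small $u_0$, and the lemma gives $f_x(u_0)<0$.
\end{proof}

\section{If all the branches are below the conductor}\label{sec:below}

From now until Proposition \ref{prop:inequality}, the singularities of $C$ are simple, that is, of type $A$, $D$ or $E$. Table \ref{tab:constants} defines two constants for each of them. The constant $\sigma(p)$ corresponds to the value $\alpha(p)$ of \cite{AFS}. The constant $\tau(p)$ is the one that our estimate produces.

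\begin{table}[H]
\caption{The constants $\sigma(p)$ and $\tau(p)$}\label{tab:constants}
\renewcommand{\arraystretch}{1.3}
\begin{tabular}{c|ccccc}
$p$&$A_k$&$D_k$&$E_6$&$E_7$&$E_8$\\ \hline
$\sigma(p)$&$(k-1)^2/\lfloor k^2/4\rfloor$&$4-2/\lfloor k/2\rfloor$&$25/8$&$24/7$&$7/2$\\
$\tau(p)$&$\sigma(A_k)$&$\sigma(D_k)$&$16/5$&$7/2$&$18/5$
\end{tabular}
\end{table}

We set $\sigma(A_1)=0$. Then $\sigma(A_{2j-1})=4-4/j$ and $\sigma(A_{2j})=4-4/j+1/j^2$, so $\sigma(A_k)$ is strictly increasing in $k$. We will also use the identities
\begin{equation}\label{eq:Q}
Q(n):=\sum_{i=1}^n\lceil i/2\rceil=\lfloor(n+1)^2/4\rfloor,\qquad n^2=\sigma(A_{n+1})\,Q(n).
\end{equation}

Let $\Gamma_x$ be the value semigroup of the branch $x$, and let $\ell_x(n)$ be the number of its elements that are less than $n$. The following lemma is proved in Appendix \ref{app}.

\begin{lemma}\label{lem:certificate}
For the branches $x$ of a simple singularity $p$, there are functions $\psi_x\colon\{0,\ldots,k_x\}\to\RR$ with $\psi_x(0)=0$ such that
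\begin{enumerate}
\item $\psi_x(1)+\cdots+\psi_x(n)\geq n^2$ for $1\leq n\leq k_x$;
\item $\sum_x\psi_x(n_x)\leq\tau(p)\max_x\ell_x(n_x)$ whenever $0\leq n_x\leq k_x$ for all $x$.
\end{enumerate}
\end{lemma}

For $p\in C$ and $t>t_*$, define
\begin{gather*}
I_p(t)=\{f\in\cO_{C,p}:\ord_xf\geq b_x(t)\text{ for all }x\mapsto p\},\\
\ell_p(t)=\dim\cO_{C,p}/I_p(t),\qquad b_p(t)=\sum_{x\mapsto p}b_x(t).
\end{gather*}

\begin{proposition}\label{prop:local}
Let $p$ be a singular point, and let $t_0\geq t_*$. Suppose that $b_x(t)\leq k_x$ for all $t>t_0$ and all $x$ over $p$. Then
\[
2\int_{t_0}^\infty b_p(t)\,dt\leq\tau(p)\int_{t_0}^\infty\ell_p(t)\,dt .
\]
\end{proposition}
\begin{proof}
Where $b_x$ is positive, it is strictly decreasing and convex, so its inverse is convex. Push Lebesgue measure on $\{t>t_0:b_x(t)>0\}$ forward by $b_x$. The result has a nonincreasing density on $(0,k_x]$. It is therefore a nonnegative superposition of Lebesgue measures on intervals $(0,v]$ with $v\leq k_x$.

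The function $v\mapsto\int_0^v\bigl(\psi_x(\lceil u\rceil)-2u\bigr)\,du$ is nonnegative at the integers by Lemma \ref{lem:certificate}(1). It is concave between consecutive integers, so it is nonnegative on $[0,k_x]$. Hence
\[
2\int_{t_0}^\infty b_x(t)\,dt\leq\int_{t_0}^\infty\psi_x(\lceil b_x(t)\rceil)\,dt .
\]
Sum over $x$, and apply Lemma \ref{lem:certificate}(2) together with $\ell_x(\lceil b_x(t)\rceil)\leq\ell_p(t)$.
\end{proof}

\section{If some branch reaches the conductor}\label{sec:above}

Let $V_t=F^1_t$ be the span of the $\eta_i$ with $\rho_i\leq t$. The ideals $I_p(t)$ define an ideal sheaf $I(t)$, and $V_t\subset H^0(I(t)\,\omega)$.

The sheaf $\fc\,\omega$ is the pushforward of $\omega_{\widetilde C}$. A dimension count then shows that $H^0(\omega)$ surjects onto $\omega/\fc\,\omega$. Thus
\begin{equation}\label{eq:independent}
h^0(J\omega)=g-\dim\cO_C/J\qquad\text{for every ideal }J\supset\fc .
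\end{equation}
Beyond the conductor the conditions need not be independent. We replace \eqref{eq:independent} by a form of Clifford's theorem for torsion-free sheaves (compare \cite{EKS}) that keeps track of trace ideals.

\begin{lemma}\label{lem:trace}
Let $R$ be the complete local ring of $C$ at a point. Let $I=\{f\in R:\ord_xf\geq n_x\text{ for all }x\}$, where the $n_x$ are nonnegative integers, and let $J=I\cdot(R:I)$.
\begin{enumerate}
\item If $n_x\leq c_x$ for all $x$, then $J=I\supset\fc$.
\item If $R$ has multiplicity at most two, or if $n_x\geq c_x$ for some $x$, then $J\supset\fc$ and $\dim R/I+\dim R/J\geq\sum_xn_x$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\widetilde R=\prod\widetilde R_x$ be the normalization.

(1) We have $I\supset\fc$. Since $R$ is Gorenstein, $R:I\subset R:\fc=\widetilde R$. So $I\subset J\subset R\cap I\widetilde R=I$.

(2) Let $B=I:I$. We first show that $I=aB$ for some $a\in I$. Over a reduced curve germ of multiplicity at most two, every fractional ideal is principal over its endomorphism ring \cite[\S7]{Bass}. So suppose that $R$ has multiplicity three and $n_x\geq c_x$. Then $I=\zeta^{n_x}\widetilde R_x\times I'$, where $I'$ is a fractional ideal on the union of the remaining branches, if there are any. That union has multiplicity at most two, and the same result applies.

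It follows that $J=R:B$, which contains $\fc$. Gorenstein duality gives $\dim R/J=\dim B/R$. Therefore
\[
\dim R/I+\dim R/J=\dim B/aB=\sum_x\ord_xa\geq\sum_xn_x.\qedhere
\]
\end{proof}

Call a triple point $p$ \emph{shallow at $t$} if $b_x(t)\leq k_x$ for all $x$ over $p$.

\begin{proposition}\label{prop:clifford}
If $t>t_*$ and $V_t\neq0$, then
\[
2(\dim V_t-1)\leq d-b(t)+\sum_{p\text{ shallow at }t}\bigl(b_p(t)-2\ell_p(t)\bigr).
\]
\end{proposition}
\begin{proof}
Write $I=I(t)$, $I^{-1}=\cO_C:I$ and $J=II^{-1}$. Let $\ell$ and $\theta$ be the colengths of $I$ and $J$. Apply Lemma \ref{lem:trace} with $n_x=\lceil b_x(t)\rceil$, using part (1) at the shallow points and part (2) elsewhere. We get $J\supset\fc$ and
\[
\ell+\theta\geq b(t)-\sum_{p\text{ shallow}}\bigl(b_p(t)-2\ell_p(t)\bigr).
\]
The multiplication $H^0(I\omega)\times H^0(I^{-1})\to H^0(J\omega)$ has no zero divisors, and both factors are nonzero. Hopf's lemma and \eqref{eq:independent} give $h^0(I\omega)+h^0(I^{-1})-1\leq g-\theta$. Riemann--Roch and duality give $h^0(I\omega)-h^0(I^{-1})=g-1-\ell$. Adding these, we obtain $2(h^0(I\omega)-1)\leq d-\ell-\theta$.
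\end{proof}

\section{Stability and the log canonical models}\label{sec:main}

\subsection{The numerical inequality}
Let $\tau(C)$ be the largest $\tau(p)$ over the singular points of $C$, with $\tau(C)=0$ if $C$ is smooth. When $\chi>0$, put
\[
\sigma^+(C)=\begin{cases}\sigma(A_{\chi+1})&\text{if $C$ has no triple point,}\\ 4\chi/(\chi+4)&\text{otherwise.}\end{cases}
\]
Put $\sigma^+(C)=0$ when $\chi\leq0$. Note that $\sigma(A_{\chi+1})\geq4\chi/(\chi+4)$.

\begin{proposition}\label{prop:inequality}
Let $C$ be an irreducible curve with simple singularities. Suppose that $\sigma\geq1$ and $\tau(C)<\sigma<\sigma^+(C)$. Then, for any frame on $C$, every nonzero admissible weight vector satisfies $e<\sigma|\rho|$.
\end{proposition}
\begin{proof}
We divide the argument according to the sign of $t_*$.

\textit{Case 1: $t_*>0$.} By Corollary \ref{cor:constraint}, $C$ is smooth and $b=0$. So $e\leq2dt_*$. The nonzero section $\Wr(\eta_1,\ldots,\eta_g)$ has weight $|\rho|$ and degree $g(g+1)/2$. Thus $0<t_*\leq2|\rho|/(g(g+1))$. Since $g\geq6$,
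\[
e\leq\frac{8(g-1)}{g(g+1)}|\rho|<|\rho|\leq\sigma|\rho| .
\]

In the remaining cases $t_*\leq0$. For $t>0$, Corollary \ref{cor:constraint} gives $b_x(t)=0$ over smooth points and $b_x(t)\leq k_x$ over singular points. By \eqref{eq:independent},
\begin{equation}\label{eq:upper}
\codim V_t\geq\sum_{p\text{ singular}}\ell_p(t)\qquad(t>0).
\end{equation}
Every $\rho_i$ is at least $t_*$, so
\begin{equation}\label{eq:rho}
|\rho|=\int_0^\infty\codim V_t\,dt-\int_{t_*}^0\dim V_t\,dt .
\end{equation}

\textit{Case 2: $t_*=0$.} Propositions \ref{prop:area} and \ref{prop:local}, with \eqref{eq:upper} and \eqref{eq:rho}, give $e\leq\tau(C)|\rho|$. All $\rho_i$ are nonnegative, so we are done unless $\rho=0$. In that case $e\leq0$, and $e\neq0$ because $w\neq0$.

\textit{Case 3: $t_*<0$.} Put $y(t)=d-b(t)$. This function is nonnegative, concave and nondecreasing on $(t_*,0]$, and $y(0)\geq\chi$. Proposition \ref{prop:area} reads
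\begin{equation}\label{eq:e}
e\leq2\int_0^\infty b(t)\,dt-2\int_{t_*}^0y(t)\,dt .
\end{equation}

For a triple point $p$, the values $t\in(t_*,0)$ at which $V_t\neq0$ and $p$ is shallow form an interval ending at $0$, possibly empty. Let $t_p$ be its left endpoint. Put $t_p=0$ if the interval is empty or if $p$ is a double point. Since $\sigma<4$, Proposition \ref{prop:clifford} gives, for almost all $t\in(t_*,0)$,
\[
\sigma\dim V_t\leq\sigma\Bigl(1+\frac{y(t)}2\Bigr)+\sum_{p:\ t_p<t}\bigl(2b_p(t)-\sigma\ell_p(t)\bigr).
\]
When $V_t=0$ the sum is empty and this holds trivially. Combining it with \eqref{eq:upper}, \eqref{eq:rho} and \eqref{eq:e}, we get
\begin{equation}\label{eq:total}
e-\sigma|\rho|\leq\sum_p\int_{t_p}^\infty(2b_p-\sigma\ell_p)\,dt-\int_{t_*}^0\Bigl(2y-\sigma\bigl(1+\tfrac y2\bigr)\Bigr)dt .
\end{equation}
Each term of the sum is at most $0$ by Proposition \ref{prop:local}. It remains to treat the last integral.

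\textit{Case 3a: $C$ has a triple point.} By concavity, the mean of $y$ on $(t_*,0)$ is at least $\chi/2$. So the mean of the integrand is at least $(4-\sigma)\chi/4-\sigma$. This is positive because $\sigma<4\chi/(\chi+4)$.

\textit{Case 3b: $C$ has no triple point.} Now $\dim V_t\leq1+\lfloor y/2\rfloor$. We may therefore replace the last integrand in \eqref{eq:total} by $h(y(t))$, where
\[
h(u)=2u-\sigma(1+\lfloor u/2\rfloor).
\]
Let $H(v)=\int_0^vh(u)\,du$. By \eqref{eq:Q}, $H(n)=Q(n)(\sigma(A_{n+1})-\sigma)$ for integers $n\geq0$. Since $\sigma<\sigma(A_{\chi+1})$, we have $H(n)<H(\chi)$ for $n<\chi$. The function $H$ is convex between consecutive integers, so $H(v)<H(\chi)$ for all real $v\in[0,\chi)$.

Next, $h>0$ on $[\chi,\infty)$. Indeed, $h$ increases on each interval $[2i,2i+2)$. If $2i\geq\chi$, then $h(2i)=(i+1)(\sigma(A_{2i+1})-\sigma)>0$. If $\chi=2i+1$, then $h(\chi)>0$ because $\sigma<\chi^2/(i+1)^2<2\chi/(i+1)$.

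Consequently $h(y(0))>0$, and $\int_v^{y(0)}h>0$ for $0\leq v<y(0)$. Since $y$ is concave and nondecreasing, it pushes Lebesgue measure on $(t_*,0)$ forward to a nonnegative superposition of the point mass at $y(0)$ and Lebesgue measures on intervals $[v,y(0)]$. Hence $\int_{t_*}^0h(y(t))\,dt>0$.
\end{proof}

\begin{theorem}\label{thm:stable}
Let $g\geq6$ and $1\leq\sigma<4$. Consider irreducible curves $C$ with simple singularities.
\begin{enumerate}
\item Those with $\tau(C)<\sigma<\sigma^+(C)$ form an open substack of $\cX$ that is separated and Deligne--Mumford. The map $\varphi_\alpha$ induces an open immersion of its coarse space into $\Mg(\alpha)$.
\item If $\tau(C)\leq\sigma<\sigma^+(C)$, then $C\notin\Bs(\sigma)$.
\end{enumerate}
\end{theorem}
\begin{proof}
The singularities of a curve near $C$ are obtained by deleting vertices from the Dynkin diagrams of the singularities of $C$ \cite{AGV}. By Table \ref{tab:constants}, this does not increase $\tau$. It does not decrease $\sigma^+$, because $d-\chi$ is the number of edges in the diagrams. So the locus in (1) is open. Propositions \ref{prop:criterion} and \ref{prop:inequality} now give (1), and also (2) when $\sigma>\tau(C)$.

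Suppose that $\sigma=\tau(C)$. Choose rational numbers $\sigma<\sigma_1<\sigma_2<\sigma^+(C)$. The class $\kappa-\sigma_2\lambda$ is effective and $\kappa$ is ample on $\Mg$ \cite{CH}. So $\kappa-\sigma\lambda$ and $\kappa-\sigma_1\lambda$ are big, and their bigraded section ring has finitely many homogeneous generators. The degrees of the generators that do not vanish at $C$ span a closed cone. This cone contains $\kappa-\sigma'\lambda$ for all rational $\sigma'\in(\sigma,\sigma_1]$. Hence it contains $\kappa-\sigma\lambda$.
\end{proof}

\subsection{The converse}
This direction is the character argument of \cite{AFS}, which we recall in order to fix the signs.

Let $p$ be a weighted homogeneous plane curve singularity other than a node, with graded ring $R=\bigoplus R_j$. Let $a_x$ be the weight of a homogeneous parameter $\zeta_x$ on the branch $x$. A homogeneous generator $\omega_0$ of the dualizing module has weight $-a$, where $a=k_xa_x>0$. Put
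\[
s_p=\sum_{j<a}(a-j)\dim R_j,\qquad e_p=a(\mu_p-1),\qquad\sigma(p)=e_p/s_p .
\]
For simple singularities this agrees with Table \ref{tab:constants}. For the parabolic singularities $\widetilde E_7$ and $\widetilde E_8$ it gives $4$ and $27/7$.

\begin{lemma}\label{lem:converse}
Let $C$ be an irreducible curve in $\cX$ with such a point $p$, and suppose that $\mu_p\leq d$. There is a $\Gm$-equivariant family in $\cX$ over $\Spec\CC[z]$, with general fibre $C$, on which every section $s$ of $n(\kappa-\sigma\lambda)$ restricts to
\[
s(C)\,z^{n(\sigma s_p-e_p)}
\]
times a generator. In particular, $C\in\Bs(\sigma)$ if $\sigma<\sigma(p)$.
\end{lemma}
\begin{proof}
Normalize $C$ at $p$, take the product with $\Spec\CC[z]$, and blow up the ideals $(\zeta_x,z^{a_x})$. Then reglue the singularity $R$ along the strict transforms of the sections $\zeta_x=0$, using the parameters $\zeta_x/z^{a_x}$. The special fibre $C_0$ is the partial normalization attached by nodes to the completion $E$ of $\Spec R$. Its dualizing sheaf has degrees $k_x>0$ on the components of $E$, and degree $d-\mu_p+1>0$ on the other component. So $C_0$ lies in $\cX$.

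The relative dualizing sheaf is the pullback of $\omega_C$ twisted by $-aE$. A form $z^\rho f\omega_0$, where the leading term of $f$ has weight $j$, is therefore regular along $E$ exactly when $\rho\geq a-j$. By \eqref{eq:independent}, $\lambda$ is generated by $z^{s_p}$ times a generator coming from $C$. Since $(aE)^2=-a\deg(\omega|_E)=-e_p$, the bundle $\kappa$ is generated by $z^{e_p}$ times a generator coming from $C$. The formula follows. If its exponent is negative, then regularity forces $s(C)=0$.
\end{proof}

\begin{lemma}\label{lem:domain}
Let $1\leq\sigma<4-4/g$. Then $\varphi_\alpha$ is defined at an irreducible curve $C$ in $\cX$ if and only if $C\notin\Bs(\sigma)$.
\end{lemma}
\begin{proof}
An irreducible curve with at worst nodes has $\tau=0$ and $\sigma^+=4-4/g$. By Theorem \ref{thm:stable}, $\Bs(\sigma)$ has codimension at least two among irreducible curves. Suppose that $\varphi_\alpha$ is defined near $C$. For sufficiently divisible $n$, the pullback of the corresponding very ample bundle agrees with $n(\kappa-\sigma\lambda)$ away from $\Bs(\sigma)$, compatibly with sections. This isomorphism extends across codimension two, so the sections generate at $C$. The other implication is immediate.
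\end{proof}

\subsection{Proof of the Main Theorem}
We have $\tau(p)=\sigma(p)$ in types $A$ and $D$, and having only these singularities is an open condition. So the Main Theorem is contained in the following statement.

\begin{theorem}\label{thm:large}
Let $1\leq\sigma<4$, put $N=4/(4-\sigma)=4(2-\alpha)/(8\alpha-3)$, and let $g\geq4N^2$. Let $C$ be an irreducible curve in $\cX$.
\begin{enumerate}
\item If $C$ has simple singularities and $\tau(C)\leq\sigma$, then $\varphi_\alpha$ is defined at $C$. Such curves with $\tau(C)<\sigma$ form a smooth separated Deligne--Mumford stack whose coarse space is open in $\Mg(\alpha)$.
\item If $C$ has a simple singularity $p$ with $\sigma(p)>\sigma$, then $\varphi_\alpha$ is not defined at $C$.
\item If $C$ has a singularity that is not simple and $\sigma<27/7$, then $\varphi_\alpha$ is not defined at $C$.
\end{enumerate}
\end{theorem}
\begin{proof}
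(1) Let $\delta_p$ be the delta invariant of $p$, and let $r_p$ be its number of branches. Table \ref{tab:constants} shows that $\tau(p)\geq4-4/\delta_p$, so $\delta_p\leq N$. If $\widetilde g$ is the genus of $\widetilde C$, then
\[
\chi+2=2\widetilde g+\sum r_p\geq\frac1N\Bigl(\widetilde g+\sum\delta_p\Bigr)=\frac gN\geq4N .
\]
Thus $\chi>4N-4$, which is equivalent to $\sigma<4\chi/(\chi+4)$. Theorem \ref{thm:stable} applies.

(2) We have $\sigma=4-4/N<4-4/(g-1)$. By Lemma \ref{lem:domain}, it is enough to show that $C\in\Bs(\sigma)$. If $\mu_p\leq d$, this is Lemma \ref{lem:converse}. Otherwise $p$ has type $A$ or $D$, and $C$ is a limit of irreducible curves with an $A_d$ point. These lie in the closed set $\Bs(\sigma)$, because $\sigma(A_d)>4-4/(g-1)$.

(3) A plane curve singularity that is not simple deforms to $\widetilde E_7$ or $\widetilde E_8$ \cite{AGV}. These have Milnor number at most $10\leq d$, and we conclude as in (2).
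\end{proof}

\section{Examples}\label{sec:examples}

Table \ref{tab:values} lists the first entry values in large genus. For type $E$ it gives the interval in which Theorem \ref{thm:large} places the entry value. The prediction of \cite{AFS} is the right endpoint of that interval.

\begin{table}[H]
\caption{Where the first simple singularities enter}\label{tab:values}
\begin{tabular}{ll@{\qquad}ll@{\qquad}ll}
$p$&$\alpha$&$p$&$\alpha$&$p$&$\alpha$\\ \hline
$A_2$&$9/11$&$A_7,D_4,D_5$&$5/9$&$E_6$&$[23/44,\,38/71]$\\
$A_3$&$7/10$&$A_8$&$6/11$&$E_7$&$[8/17,\,29/60]$\\
$A_4$&$2/3$&$A_9$&$23/44$&$E_8$&$[19/42,\,8/17]$\\
$A_5$&$17/28$&$A_{10}$&$113/219$&&\\
$A_6$&$49/83$&$A_{11},D_6,D_7$&$1/2$&&
\end{tabular}
\end{table}

\begin{example}
Let $g\geq145$, and let $\alpha$ be slightly less than $1/2$. Then $\varphi_\alpha$ is defined at an irreducible curve with planar singularities exactly when those singularities are among $A_1,\ldots,A_{11}$, $D_4,\ldots,D_7$ and $E_6$. The moduli space of these curves is an open subset of $\Mg(\alpha)$.
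\end{example}

\subsection{Hyperelliptic tails and critical values}
Let $F=0$ be the weighted homogeneous equation of a singularity $p$. Add terms of lower weight so that the affine curve becomes smooth. Its smooth completion, marked by the points at infinity, is a \emph{$p$-tail}. Such tails arise in stable reduction \cite{Hassett}.

An $A_{2j}$-tail is a hyperelliptic curve of genus $j$ with a Weierstrass point. An $A_{2j+1}$-tail is a hyperelliptic curve of genus $j$ with two conjugate points. A $D_k$-tail is an $A_{k-1}$-tail with one more marked point.

Call $\alpha_0$ \emph{critical} if, for all small $\varepsilon>0$, the natural birational map between $\Mg(\alpha_0+\varepsilon)$ and $\Mg(\alpha_0-\varepsilon)$ is not an isomorphism.

\begin{corollary}\label{cor:walls}
Let $g\geq6$. Let $p$ be $A_k$ with $2\leq k<g$, or $D_k$ with $5k\leq2g+2$.
\begin{enumerate}
\item The value $\alpha(p)$ is critical. In particular, there are at least $g-2$ critical values.
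\item Let $C'$ be a stable curve of genus $g$ formed by attaching a $p$-tail to a smooth connected curve. For $\alpha\leq1$, the curve $C'$ lies in the stable base locus of $K+\alpha\delta$ if and only if $\alpha<\alpha(p)$.
\end{enumerate}
\end{corollary}
\begin{proof}
Let $C$ be an irreducible curve whose only singularity is $p$. Then $\chi=2g-1-k$, and the bounds on $k$ give $\sigma(p)<\sigma^+(C)$.

(1) The case $k=2$ is \cite{HH1}. For $k\geq3$, Theorem \ref{thm:stable} shows that $\varphi_\alpha$ is defined at $C$ for $\alpha=\alpha(p)-\varepsilon$. Lemmas \ref{lem:converse} and \ref{lem:domain} show that it is not defined there for $\alpha=\alpha(p)+\varepsilon$. The values $\alpha(A_k)$ are distinct.

(2) Choose $C$ so that its pointed normalization is the given smooth curve. Rescaling the lower weight terms degenerates $C'$ equivariantly to the curve $C_0$ of Lemma \ref{lem:converse}, with the inverse action of $\Gm$. On this family a section restricts to $s(C')z^{n(e_p-\sigma s_p)}$. So $C'\in\Bs(\sigma)$ for $\sigma>\sigma(p)$.

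At $\sigma=\sigma(p)$, Theorem \ref{thm:stable}(2) gives a section with $s(C)\neq0$. Both exponents are now zero, so $s(C_0)\neq0$ and $s(C')\neq0$. For $\alpha>\alpha(p)$, multiply powers of $s$ by sections of multiples of the ample class $K+\delta$.
\end{proof}

\section{Future work}

The constants $\tau(E_k)$ are larger than the predicted ones. For $E_6$, the function $b_x(t)=\max\{4-t,0\}$ gives equality in Proposition \ref{prop:local} with $t_0=0$. Closing the gap by this method will therefore require further constraints on admissible weights.

A second problem is to treat reducible curves. The estimate of Section \ref{sec:below} is local, but the argument of Section \ref{sec:above} uses irreducibility. The dangling singularities of \cite{AFS} indicate that the answer will depend on the subcurves as well as on the singular points.

\appendix

\section{Proof of Lemma \ref{lem:certificate}}\label{app}

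Write $\tau=\tau(p)$ and $\ell=\max_x\ell_x(n_x)$. If $\ell=0$, then all $n_x$ vanish, so in condition (2) we may assume $\ell\geq1$. We give $\psi_x(n)$ for $n\geq1$. A smooth branch has $\ell_x(n)=n$, and a branch of multiplicity two has $\ell_x(n)\geq\lceil n/2\rceil$.

\textit{Type $A_{2j-1}$.} There are two smooth branches, with $k_x=j-1$. Take $\psi_x(n)=\tau n/2$. Condition (2) is clear. Condition (1) says $\tau\geq4n/(n+1)$ for $n\leq j-1$, which holds because $\tau=4-4/j$.

\textit{Type $A_{2j}$.} There is one branch, with $k_x=2j-1$. Take $\psi_x(n)=\tau\lceil n/2\rceil$. Condition (2) is clear. By \eqref{eq:Q}, condition (1) says $\tau\geq\sigma(A_{n+1})$ for $n\leq2j-1$, which holds by monotonicity.

\textit{Type $D_{2j}$.} The transverse smooth branch has $k_x=1$, and there we take $\psi_x(1)=1$. The other two branches are smooth with $k_x=j-1$, and there we take $\psi_x(n)=(\tau n-1)/2$. The sum in (2) is at most $1+(\tau\ell-1)$. Condition (1) says $\tau\geq4-2/(n+1)$ for $n\leq j-1$, which holds because $\tau=4-2/j$.

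\textit{Type $D_{2j+1}$.} Treat the smooth branch as before. The other branch has multiplicity two and $k_x=2j-1$, and there we take $\psi_x(n)=\tau\lceil n/2\rceil-1$. Condition (2) follows as before. Condition (1) says $\tau\geq n(n+1)/Q(n)$. The right side equals $4-4/(n+1)$ for odd $n$ and $4-4/(n+2)$ for even $n$. For $n\leq2j-1$ it is at most $4-2/j$.

\textit{Types $E_6$ and $E_8$.} Take $\psi_x=\tau\ell_x$, so that (2) is an equality. For $\Gamma_x=\langle3,4\rangle$ we have $k_x=5$, and the partial sums of $\ell_x$ are $1,2,3,5,8$. For $\Gamma_x=\langle3,5\rangle$ we have $k_x=7$, and they are $1,2,3,5,7,10,14$. The largest ratios of $n^2$ to the $n$th partial sum are $16/5$ and $18/5$, respectively.

\textit{Type $E_7$.} On the smooth branch, $k_x=2$ and we take $\psi_x=(1,3)$. On the cuspidal branch, $k_x=4$ and $\ell_x=(1,1,2,3)$, and we take $\psi_x=(5/2,\,5/2,\,4,\,15/2)$. The partial sums are $1,4$ and $5/2,\,5,\,9,\,33/2$, which gives (1). For $\ell=1,2,3$ the sum in (2) is at most $7/2$, $7$ and $21/2$, respectively. \qed

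\begin{thebibliography}{99}

\bibitem{AFS} J. Alper, M. Fedorchuk and D. I. Smyth, \emph{Singularities with $\Gm$-action and the log minimal model program for $\Mg$}, J. Reine Angew. Math. 721 (2016); arXiv:1010.3751.

\bibitem{AFSW} J. Alper, M. Fedorchuk, D. I. Smyth and F. van der Wyck, \emph{Second flip in the Hassett--Keel program: a local description}, Compos. Math. 153 (2017); and the sequels by the first three authors, \emph{Existence of good moduli spaces}, ibid., and \emph{Projectivity}, Int. Math. Res. Not. (2017).

\bibitem{AGV} V. I. Arnold, S. M. Gusein-Zade and A. N. Varchenko, \emph{Singularities of differentiable maps}, Vols. I and II, Birkh\"auser, 1985 and 1988.

\bibitem{Bass} H. Bass, \emph{On the ubiquity of Gorenstein rings}, Math. Z. 82 (1963).

\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, \emph{Existence of minimal models for varieties of log general type}, J. Amer. Math. Soc. 23 (2010).

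\bibitem{BC} S. Boucksom and H. Chen, \emph{Okounkov bodies of filtered linear series}, Compos. Math. 147 (2011).

\bibitem{CLV} S. Cacciola, A. F. Lopez and F. Viviani, \emph{Moriwaki divisors and the augmented base loci of divisors on the moduli space of curves}, Michigan Math. J. 65 (2016).

\bibitem{CY} D. Chen and F. Yu, \emph{Gorenstein singularities with $\Gm$-action and moduli spaces of holomorphic differentials}, arXiv:2507.09078.

\bibitem{CH} M. Cornalba and J. Harris, \emph{Divisor classes associated to families of stable varieties, with applications to the moduli space of curves}, Ann. Sci. \'Ec. Norm. Sup. 21 (1988).

\bibitem{Deligne} P. Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. 67 (1987).

\bibitem{EKS} D. Eisenbud, J. Koh and M. Stillman, \emph{Determinantal equations for curves of high degree}, Amer. J. Math. 110 (1988).

\bibitem{Fedorchuk} M. Fedorchuk, \emph{Moduli spaces of hyperelliptic curves with $A$ and $D$ singularities}, Math. Z. 276 (2014).

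\bibitem{GMP} D. Gori, L. Modin and M. Pernice, \emph{The local geometry of the stack of $A_r$-stable curves}, arXiv:2603.29853; \emph{Obstructions to the existence of good moduli spaces of $A_r$-stable curves}, arXiv:2607.12059.

\bibitem{Adm} \emph{The moduli space of admissible $A_r$-stable curves}, arXiv:2612.14163.

\bibitem{Hartshorne} R. Hartshorne, \emph{Generalized divisors on Gorenstein curves and a theorem of Noether}, J. Math. Kyoto Univ. 26 (1986).

\bibitem{Hassett} B. Hassett, \emph{Local stable reduction of plane curve singularities}, J. Reine Angew. Math. 520 (2000).

\bibitem{HH1} B. Hassett and D. Hyeon, \emph{Log canonical models for the moduli space of curves: the first divisorial contraction}, Trans. Amer. Math. Soc. 361 (2009).

\bibitem{HH2} B. Hassett and D. Hyeon, \emph{Log minimal model program for the moduli space of stable curves: the first flip}, Ann. of Math. 177 (2013).

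\bibitem{JS} J. Jackson and D. Swinarski, \emph{The worst destabilizing 1-parameter subgroup for toric rational curves with one unibranch singularity}, arXiv preprint, February 2025.

\bibitem{KM} S. Keel and S. Mori, \emph{Quotients by groupoids}, Ann. of Math. 145 (1997).

\bibitem{King} A. D. King, \emph{Moduli of representations of finite-dimensional algebras}, Quart. J. Math. 45 (1994).

\bibitem{Mumford} D. Mumford, \emph{Stability of projective varieties}, Enseign. Math. 23 (1977).

\bibitem{MFK} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric invariant theory}, third edition, Springer, 1994.

\bibitem{TV} L. Tasin and F. Viviani, \emph{The Hassett--Keel program via $\Theta$-stability}, arXiv:2608.14099.

\bibitem{Xiao} G. Xiao, \emph{Fibered algebraic surfaces with low slope}, Math. Ann. 276 (1987).

\end{thebibliography}

\end{document}
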